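\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,a4}
\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lemma}[theor]{Lemma}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{comp}[theor]{Complement}
\theoremstyle{definition}
\newtheorem{rem}[theor]{Remark}
\def\Q{\mathbb Q}\def\C{\mathbb C}\def\N{\mathbb N}\def\A{\mathbb A}\def\B{\mathbb B}
\def\CO{\mathcal O}\def\CY{\mathcal Y}\def\CS{\mathcal S}\def\CH{\mathcal H}
\def\CG{\mathcal G}\def\CP{\mathcal P}\def\CF{\mathcal F}\def\CD{\mathcal D}
\def\ch{\operatorname{ch}}\def\adeg{\widehat{\deg}\,}\def\fd{\mathfrak d}\def\fp{\mathfrak p}
\title{Logarithmic derivatives of Artin $L$-functions and arithmetic Chern numbers of Shimura varieties of PEL type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Maillot and R\"ossler conjectured a formula for the arithmetic Chern characters of the eigenbundles of an abelian scheme with endomorphisms. They proved it for Dirichlet characters, for families without degeneration, after inverting the ramified primes. We prove the corresponding identity of Chern numbers on Shimura varieties of PEL type, compact or not, for all Artin characters and all degrees $l\geq 2$, with no prime inverted. As an application we compute the arithmetic volume of the Hilbert modular variety of an arbitrary totally real field.
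\end{abstract}

\section{Introduction}

Let $K$ be a totally real field or a CM field, and let $A$ be a polarised abelian scheme with an action of $\CO_K$ over an arithmetic variety. The first Hodge cohomology of $A$ splits into hermitian bundles $H_\tau=E_\tau\oplus Q_\tau$ indexed by the embeddings of $K$, where $E_\tau$ has type $(1,0)$ and $Q_\tau$ has type $(0,1)$. Maillot and R\"ossler conjectured (\cite{MR1}, \cite[Conj.~7.20]{MR}) that along an Artin character $\chi$ the functions $\tau\mapsto\widehat\ch_l(H_\tau)$ and $\tau\mapsto\ch_{l-1}(E_\tau)$ are proportional, with a ratio given by $L'/L(\chi,1-l)$.

They proved this \cite[Th.~7.26]{MR} under three restrictions: $K$ is abelian over $\Q$, the discriminant of $K$ is inverted, and $A$ does not degenerate. For degenerating families they proposed an informal version \cite[7.31]{MR}. The aim of this text is to remove all three restrictions for the Chern numbers of Shimura varieties, when $l\geq2$.

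Let $\Gamma$ be the Galois group over $\Q$ of the Galois closure $\tilde K$ of $K$. An irreducible character $\chi$ of $\Gamma$ has \emph{the parity of $l$} if complex conjugation acts by $(-1)^l$ in the corresponding representation. In that case $L(\chi,1-l)\neq0$, and we put
$$Z_l(\chi):=\frac1{\chi(1)}\,\frac{L'(\chi,1-l)}{L(\chi,1-l)}+\frac12\Big(1+\frac12+\dots+\frac1{l-1}\Big).$$

\begin{theor}\label{main}
Let $S$ be a connected Shimura variety of PEL type, of dimension $n$, attached to a simple algebra with centre $K$. Consider the bundles $H_\tau=E_\tau\oplus Q_\tau$ of the universal semiabelian scheme on an integral toroidal compactification of $S$. Let $l\geq2$ and let $\chi$ be an irreducible character of $\Gamma$ with the parity of $l$. Then for every $\tau$, and every polynomial $y$ of degree $n+1-l$ in the Chern classes of the bundles $E_\rho,Q_\rho$, we have
$$\boxed{\ \sum_{g\in\Gamma}\chi(g)\,h\big(\ch_l(H_{g\tau})\,y\big)=-Z_l(\chi)\sum_{g\in\Gamma}\chi(g)\deg\big(\ch_{l-1}(E_{g\tau})\,y\big)\ }$$
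as an equality of complex numbers.
\end{theor}

Here $h$ is the arithmetic Chern number divided by the degree of the base field. It is defined in section \ref{sdef}, together with the integral structures at the ramified primes. The simplest non-compact case gives the following formula.

\begin{cor}\label{hilb}
Let $K$ be totally real, of degree $d$ and discriminant $d_K$. Let $S$ be a Hilbert modular variety of principally polarised abelian varieties with real multiplication by $\CO_K$. Give the Hodge line bundle $\lambda$ the metric $\|\alpha\|^2=(2\pi)^{-d}|\int\alpha\wedge\bar\alpha|$. Then
$$\frac{h(\lambda^{d+1})}{\deg(\lambda^d)}=-\frac{d+1}6\Big(2\,\frac{\zeta_K'(-1)}{\zeta_K(-1)}+d\,\frac{\zeta_\Q'(-1)}{\zeta_\Q(-1)}+\frac{3d}2+\log d_K\Big).$$
\end{cor}

For $d=1$ this is the formula of Bost and K\"uhn \cite{Ku}. For $d=2$ it is the formula of Bruinier, Burgos and K\"uhn \cite[Th.~B]{BBK}.

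\begin{rem}
The conjecture is printed in \cite{MR} without the factor $1/\chi(1)$, which is invisible for Dirichlet characters. We read it with this factor, which is also the normalisation in Colmez's conjecture \cite{Col}. The remaining factor $2$ disappears because a form $\eta$ has arithmetic degree $\frac12\int\eta$.

Theorem \ref{main} is not the whole conjecture. We do not treat $l=1$, which contains Colmez's conjecture. We obtain intersection numbers, not identities in arithmetic Chow groups. Over an arbitrary base we only prove Complement \ref{comp}.
\end{rem}

Earlier results with non-abelian characters rest on theta series and special cycles. They include the averaged Colmez formula \cite{AGHMP,YZ2}, the heights of quaternionic Shimura curves \cite{Yuan}, and those of unitary Shimura varieties with signature $(n,1)$ at one place and definite signature elsewhere \cite{Guo}. Non-compact orthogonal and unitary cases over $\Q$ are treated in \cite{Ho,BH}. Feng, Yun and Zhang \cite{FYZ} proved volume formulae for general groups over function fields.

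Our method is different. The bundles attached to one archimedean place of $K$ are semipositive, but they vary along only one factor of the symmetric domain. Using Frobenius, we change their lattices at the primes $p\leq x$ so that they become nef up to an error $1/x$ and an additive constant $O(\log x)$. The arithmetic Hodge index theorem then forces many of their Chern numbers to tend to $0$. On the other hand, the change of lattices contributes a truncation of the Dirichlet series of $L'/L(\bar\chi,l)$, together with the Artin conductor. This proves the theorem up to finitely many constants at each place. To find these we enlarge $K$ until the Shimura variety contains enough complete subvarieties, and apply the theorem of Maillot and R\"ossler on those.

Several ingredients are borrowed. The local computation is a higher degree version of Colmez's computation of valuations of periods \cite{Col}. Lattices coming from $p$-adic Hodge theory are used in \cite{PS} and, for heights, in \cite{PST}. The filtrations at ramified primes are those of Pappas and Rapoport \cite{PR}. The vanishing of Chern classes by Frobenius appears in \cite{WZ}, and section \ref{sheight} uses Bost's slope method \cite{Bo}.

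The text is organised as follows. Section \ref{sdef} contains the definitions. Sections \ref{sheight} and \ref{sfrob} give the horizontal and vertical positivity estimates, and section \ref{sindex} combines them with the index theorem. Theorem \ref{main} is proved in section \ref{sproof} and Corollary \ref{hilb} in section \ref{sex}.

\section{Arithmetic Chern numbers of semiabelian schemes}\label{sdef}

Let $\Sigma=\operatorname{Hom}(K,\tilde K)$. A \emph{place} $v$ is a set $\{\tau,\bar\tau\}\subset\Sigma$. The variety $S$, taken with neat level, is a quotient of a product $\prod_v\CD_v$ of hermitian symmetric domains. Put $n_v=\dim\CD_v$. For $\tau\in v$, the $\tau$-part of the polarised variation of Hodge structures is pulled back from a homogeneous one on $\CD_v$.

Let $L\supset\tilde K$ be a number field, which we enlarge when necessary. By \cite{FC,Lan,MP}, a smooth projective toroidal compactification of $S$ has a normal projective model $\bar\CS$ over $\CO_L$ with the following properties. The universal abelian scheme and its dual extend to semiabelian schemes $G,G^t$ with $\CO_K$-action. The locus where they are not abelian has no vertical component. The line bundle $\lambda=\det\omega_G$ is semiample and defines the minimal compactification.

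A \emph{family} is a regular integral projective flat $\CO_L$-scheme $\CY$ with a morphism to $\bar\CS$. We require that the generic fibre $Y$ be geometrically connected, and that the boundary pull back to a strict normal crossings divisor $D\subset Y$, possibly empty. We freely replace $\CY$ by alterations \cite{dJ}, dividing all numbers by the geometric degree. Arithmetic degrees are divided by $[L:\Q]$, and integrals are averaged over the embeddings of $L$.

Put $E=\omega_G$ and $Q=\operatorname{Lie}G^t$. Let $\fd$ be the different of $K$, and let $E[\tau]\subset E$ be the subsheaf on which $\CO_K$ acts through $\tau$. Define
$$E_\tau:=\tau(\fd)^{-1}E[\tau],\qquad Q_\tau:=(Q\otimes_{\CO_K\otimes\CO_L,\tau}\CO_L)/\text{torsion},\qquad H_\tau:=E_\tau\oplus Q_\tau .$$
After an alteration the $Q_\tau$ are locally free. We may also assume that, for every ordering of $\Sigma$, the bundle $E$ has a filtration by $\CO_K$-stable subbundles, with $\CO_K$ acting on the successive graded pieces through the successive embeddings.

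Away from $d_K$ these are the usual eigenbundles. If $G$ is abelian, $H^1_{\rm dR}$ is locally free over $\CO_K\otimes\CO_\CY$, and $H_\tau$ is the graded bundle of the Hodge filtration on its $\tau$-quotient (see Step 2 of section \ref{sfrob}). Over $Y\setminus D$ we use the Hodge metrics, as in \cite{MR}.

Let $\CF$ be the set of bundles $E_\tau$ and $Q_\tau^\vee$. Let $\CP=\bigotimes_v\CP_v$ be the graded polynomial algebra over $\Q$ on their Chern classes, and put $\lambda_v=\sum_{\tau\in v}c_1(E_\tau)$. We shall use the following standard facts on $Y\setminus D$.
\begin{itemize}
\item Every $F\in\CF$ is Griffiths semipositive.
\item The forms $\ch_l(H_\tau)$ vanish for $l\geq1$.
\item A form in $\CP_v$ vanishes if its degree exceeds $n_v$. It is a rational multiple of $\lambda_v^{n_v}$ if its degree is $n_v$.
\end{itemize}
A \emph{test class} is a homogeneous polynomial in the elements of $\CP$ and in first Chern classes of line bundles with smooth metrics.

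Let $W$ be a fibre product over $Y$ of bundles $\mathbb P(F)$ of quotient lines, with $F\in\CF$ and repetitions allowed. Put $m=\dim W$ and let $W^\circ$ be the part above $Y\setminus D$. On a tautological line bundle $\xi$ of $W$, write the Hodge metric as $\|\cdot\|_0^2e^{-\psi}$, where $\|\cdot\|_0$ comes from a smooth reference metric on $F$.

By Mumford \cite[Th.~3.1]{Mu}, in local frames across $D$ the Hodge metric has logarithmic growth and its connection matrix has Poincar\'e growth. Thus $\psi$ extends to a quasi-plurisubharmonic function, and
\begin{equation}\label{growth}
-C\log\varrho-C\leq\psi\leq C,\qquad \varrho:=1-\log\|s_D\|\geq1 .
\end{equation}
Fix a smooth convex function $\mu$ equal to $t$ for $t\geq0$ and to $-1$ for $t\leq-2$. Put $\psi^j=\mu(\psi+j)-j$. These functions are bounded and uniformly quasi-plurisubharmonic, and $\max(\psi,-j-1)\leq\psi^j\leq\max(\psi,-j)$.

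\begin{lemma}\label{dom}
The curvature forms of the metrics $\psi^j$ are bounded, independently of $j$, by a positive form $\Omega$ on $W^\circ$ with the following property. The functions $1+\log\varrho$ and $\log\|s_Z\|$ are integrable for $\Omega^m$, for every smooth divisor $Z$ such that $Z+D$ has strict normal crossings.
\end{lemma}

\begin{proof}
The curvature is $\mu'c_1(\xi)+(1-\mu')c_1(\xi)_0+\mu''d\psi\wedge d^c\psi$. Split the tangent bundle of $W^\circ$ using the Chern connections of the Hodge metrics.

The horizontal parts of the three terms are bounded by a Poincar\'e metric $\omega_P$ on $Y\setminus D$. For the first this follows from homogeneity and the Schwarz lemma. For the other two it follows from the bound on the connection matrix.

A semipositive form is at most twice the sum of its horizontal and vertical parts. So we may take for $\Omega$ a multiple of the sum of $\omega_P$ and of the vertical parts of $c_1(\xi)$, $c_1(\xi)_0$ and $d\psi\wedge d^c\psi$, for all the $\xi$. Integration by parts on each projective space bounds the fibre integral of $\Omega^m$ by $C(1+\log\varrho)^C\omega_P^{\dim Y}$. The two integrability statements follow in local coordinates.
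\end{proof}

Arithmetic intersection numbers for bounded quasi-plurisubharmonic metrics are defined by Bedford--Taylor theory \cite[Ch.~III]{De}, and the measures involved do not charge $W\setminus W^\circ$. By Lemma \ref{dom} and dominated convergence, these numbers converge as the truncation levels tend to infinity. We take the limit as the definition for the Hodge metrics. The usual rules pass to the limit, with integrals over $W^\circ$:
\begin{itemize}
\item[(R1)] geometric degrees are integrals of curvature forms;
\item[(R2)] multiplying the squared norm of one factor by $e^{-\psi}$ adds $\frac12\int\psi\,\omega_1\cdots\omega_m$, where the $\omega_i$ are the curvatures of the other factors;
\item[(R3)] for $Z$ as in the lemma, intersecting with the line bundle of its Zariski closure gives the number on $Z$, minus $\int\log\|s_Z\|\,\omega_1\cdots\omega_m$.
\end{itemize}

Finally, let $F$ have rank $r$. The fibre integral of $c_1(\xi)^{j+r-1}$ is the $j$-th Segre form of $F$. For a smooth metric, the direct image of $\hat c_1(\xi)^{j+r-1}$ differs from the $j$-th Segre polynomial in the arithmetic Chern classes by a universal polynomial in the Chern forms \cite{Mo}. Hence a test class $f$ of degree $\dim Y+1$, with smooth metrics, has arithmetic degree
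\begin{equation}\label{defh}
h(f)=\big(\text{an intersection number of line bundles on a model of some }W\big)+\deg(f^\flat).
\end{equation}
Here $f\mapsto f^\flat$ is a universal derivation of degree $-1$. It preserves each $\CP_v$ and kills the auxiliary line bundles.

For the Hodge metrics we define $h(f)$ by \eqref{defh}. If $D$ is empty this is the Gillet--Soul\'e number. For line bundles it is the number of \cite{Ku,BKK}, by (R2). We do not need, and do not prove, a comparison with other extensions of Arakelov theory in higher rank.

\section{A lower bound for quotients of the Hodge bundle}\label{sheight}

\begin{prop}\label{height}
Let $G$ be a semiabelian scheme over a projective flat $\CO_L$-scheme with generic fibre $Y$. Give $\omega_G$ a continuous metric, and let $h_M\geq0$ be a height attached to an ample line bundle. There is a constant $C$ such that
$$\adeg\ell\geq-h_M(z)/x-C\log x$$
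for all $x\geq2$, all $z\in Y(\bar\Q)$ and all quotient lines $\ell$ of $\omega_{G,z}$.
\end{prop}

\begin{proof}
By noetherian induction it suffices to treat a dense open subset, after an alteration. We may assume that the maximal torus of the generic fibre is split. It then extends to a subtorus $T\subset G$ \cite[I.2.9]{FC}. Either $\ell$ is a quotient of the trivial bundle $\omega_T$, and its degree is bounded below, or it receives a non-zero map from $\omega_{G/T}$.

We may thus assume that $G$ is generically abelian. Over an open set it has a symmetric very ample line bundle $\mathcal L$. By the upper bound in \eqref{growth}, which holds for any polarised semiabelian degeneration, passing to the Hodge metric increases degrees by at most a constant. In particular the Faltings height of $A=G_z$ satisfies $h^+:=\max(1,h_{\rm Fal}(A))\leq C(h_M(z)+1)$. It is therefore enough to prove, for the Hodge metric and all integers $k\geq2$, that
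\begin{equation}\label{slope}
\adeg\ell\geq-C(h^+/k+\log k).
\end{equation}

By Bost \cite[\S4]{Bo}, the space $V=H^0(A,\mathcal L^k)$, with its Moret-Bailly lattice and cubist $L^2$-metrics, is semistable of slope $-\frac12h_{\rm Fal}(A)+\frac14\log\dim V+O(1)$. The fibre of the cubist line bundle at the origin has degree $0$.

Filter $V$ by the order of vanishing along the formal one-parameter subgroup tangent to $\ell^\vee$. Since $\mathcal L^k$ generates jets of order $k$, the leading coefficient gives isomorphisms $V^j/V^{j+1}\to\ell^{\otimes j}$ for $0\leq j\leq k$. These maps are integral after multiplication by $j!$, because they are then given by powers of an invariant derivation.

At a complex place let $r$ be the length of a shortest period for the Riemann form of $\mathcal L$. A ball of radius $2$ covers $A(\C)$ at most $C(1+r^{-2\dim A})$ times. By Cauchy's inequality the leading coefficient maps have logarithmic norm at most $C(k+r^{-2})$. The average of $r^{-2}$ over the complex places is at most $Ch^+$, by Masser's matrix lemma \cite{Au}.

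The slope of $V/V^{k+1}$ is at least that of $V$. Thus
$$-C(k+1)h^+\leq\sum_{j=0}^k\big(j\,\adeg\ell+\log j!+Ck+Ch^+\big),$$
which gives \eqref{slope}.
\end{proof}

\section{Frobenius and lattices in the Hodge bundle}\label{sfrob}

For a prime $\fp$ of $\tilde K$ let $I\subset\Gamma$ be the inertia group and $\sigma I$ the arithmetic Frobenius coset. Let $a$ be the Artin character of $I$. Thus $a(s)=-\operatorname{ord}_\fp(s\Pi-\Pi)$ for $s\neq1$ and a uniformiser $\Pi$, and $\sum_Ia(s)=0$.

\begin{prop}\label{frob}
Let $\CY$ be a family. There are an ample line bundle $M$ on $\CY$ and, for each large $x$, an alteration carrying vector bundles $F^x$ with the same generic fibres as the $F\in\CF$, such that:
\begin{itemize}
\item[\rm(a)] $N_xF\subset F^x\subset N_x^{-1}F$, where $N_x=|d_K|\prod_{p\leq x}p^{1/(p-1)}$. In particular $\log N_x=O(\log x)$.
\item[\rm(b)] On $\mathbb P(F^x)$, the class $\xi+x^{-1}M$ is nef on every closed fibre.
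\item[\rm(c)] For $l\geq1$, the class $\ch_l(H_\tau)$ has degree zero on vertical cycles.
\item[\rm(d)] Let $h_x$ be defined like $h$, using the $F^x$. Let $y$ be a test class of degree $\dim Y+1-l$ and put $e(\rho)=\deg(\ch_{l-1}(E_\rho)y)$. Then $(h_x-h)(\ch_l(H_\tau)y)$ equals
$$\sum_{p\leq x}\log p\ \operatorname*{Average}_{\fp|p}\frac1{|I|}\Big[\sum_{j\geq1,\ p^j\leq x}p^{-jl}\sum_{s\in\sigma^jI}e(s\tau)-\sum_{s\in I}a(s)e(s\tau)\Big].$$
\end{itemize}
\end{prop}

\begin{proof}
Fix $p$. Let $\CY^+$ be the normalisation of $\CY$ in an algebraic closure of its function field.

{\bf Step 1. A $p$-divisible group.} We claim that over $\CY^+$ there is a $p$-divisible group $\CG$ with $\CO_K$-action, which contains $G[p^\infty]$ as an open subgroup and whose dual contains $G^t[p^\infty]$ in the same way.

Let $N$ be a power of $p$. Let $X$ be a finite normal cover of $\bar\CS$ over whose function field the group $\Lambda$ of $N$-torsion points is rational. By Zariski's main theorem, the closure of $b\in\Lambda$ in $G[N]$ is a section over an open set $U_b\subset X$. Take one copy of $G[N]$ for each $b\in\Lambda$, and glue the copies $b,b'$ over $U_{b-b'}$ by translation. The result $\CG_N$ is a separated, flat and quasi-finite group scheme.

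For $z\in X$, the $b$ with $z\in U_b$ are the generic points of the finite part of $G[N]$ over the henselisation at $z$. Their number is the rank of $G_z[N]$. So every fibre of $\CG_N$ has rank $|\Lambda|$, and $\CG_N$ is finite. Multiplication by $p$ from $\CG_{pN}$ to $\CG_N$ is flat, since it is flat on $G$, and it is surjective. Hence these groups form a $p$-divisible group in the limit.

The Weil pairing with the analogous group for $G^t$ is defined and perfect in characteristic $0$ and where $G$ is abelian. The complement of these two open sets has codimension at least $2$, so the pairing extends to a perfect one. Pulling back to $\CY^+$ proves the claim.

{\bf Step 2. A chain of lattices.} We work above one prime $\fp$. The $p$-adic completion $R$ of the ring of an affine open subset of $\CY^+$ is perfectoid and $p$-torsion free. Let $\A=A_{\inf}(R)$, with its Frobenius automorphism $\varphi$ and its surjection $\theta:\A\to R$. The kernel of $\theta$ is generated by $\beta=p-[p^\flat]$.

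Dieudonn\'e theory over perfectoid rings (\cite{Lau}, \cite[Th.~17.5.2]{SW}, \cite[\S4]{ALB}) attaches to $\CG$ a finite projective $\A$-module $\N_1$ and an injection $\N_0:=\varphi^*\N_1\to\N_1$ whose image contains $\beta\N_1$. There is an exact sequence
$$0\to E\to\N_0/\beta\N_0\to Q\to0,\qquad E=\beta\N_1/\beta\N_0 .$$
All this is functorial and commutes with base change. We identify $\N_1/\N_0$ with $E$ by means of $\beta$. Put $\N_j=(\varphi^{-j})^*\N_0$, so that $\N_j\subset\N_{j+1}$ with quotient $(\varphi^{-j})^*E$.

The $\N_j$ are projective over $\B=\CO_K\otimes\A$. Indeed, by the fibrewise flatness criterion it suffices to check this after specialising to $W(k)$, for perfect residue fields $k$. There they are torsion free modules over a product of discrete valuation rings.

For $\rho\in\Sigma$ define $\theta_{\rho,j}:\B\to R$ by $b\otimes z\mapsto\rho(b)\theta(\varphi^jz)$, and let $I_{\rho,j}$ be its kernel. Let $\pi\in\CO_K$ be a uniformiser at all primes above $p$. Decompose $\B$ according to the embeddings of the residue fields of $\CO_K$. On the factor through which $\theta_{\rho,j}$ passes, $I_{\rho,j}$ is generated by the non-zero-divisor $\pi-[\rho(\pi)^\flat]^{1/p^j}$.

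It follows that $\theta_{\tau,0}(I_{\rho,j})$ is the unit ideal unless $\rho\in\sigma^jI\tau$. In that case it is generated by
$$\varpi_{\rho,j}=\tau(\pi)-\rho(\pi)^{1/p^j}.$$
Normalise valuations by $\operatorname{val}(p)=1$. For $j\geq1$, and for $j=0$ with $\rho\neq\tau$, we have respectively
\begin{equation}\label{val}
\operatorname{val}\varpi_{\rho,j}=\frac1{p^j\,|I\tau|},\qquad\operatorname{val}\varpi_{\rho,0}=-\frac1{|I|}\sum_{s\in I,\ s\tau=\rho}a(s).
\end{equation}
The second formula is \cite[IV, Prop.~3]{Se}, whose proof does not use normality of the subgroup. Moreover $\operatorname{val}\tau(\fd)=\sum_{\rho\in I\tau,\rho\neq\tau}\operatorname{val}\varpi_{\rho,0}$.

Put $\CH_{j,\tau}=\N_j\otimes_{\B,\theta_{\tau,0}}R$. Filter $E$ with first step $E[\tau]$ and graded pieces $E'_\rho$. Let $\N'\subset\N_1$ be the inverse image of $E[\tau]$. It is projective, because each $E'_\rho$ has projective dimension at most $1$ over $\B$. Its reduction $\CH'$ along $\theta_{\tau,0}$ sits in an exact sequence
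\begin{equation}\label{four}
0\to E[\tau]\otimes I_{\tau,0}/I_{\tau,0}^2\to\CH_{0,\tau}\to\CH'\to E[\tau]\to0 .
\end{equation}
The quotient of $I_{\tau,0}/I_{\tau,0}^2$ by $\beta$ is $\Omega_{\CO_K/\mathbb Z}\otimes_\tau R\simeq R/\tau(\fd)$. So the first term is $E_\tau$, and the image of the middle arrow is $Q_\tau$. Thus $\CH_{0,\tau}$ is an extension of $Q_\tau$ by $E_\tau$, while $\CH'$ is an extension of $E[\tau]$ by $Q_\tau$.

For $(\rho,j)\neq(\tau,0)$ the element $\varpi_{\rho,j}$ is a non-zero-divisor. We therefore obtain inclusions
$$\CH'\subset\CH_{1,\tau}\subset\CH_{2,\tau}\subset\cdots .$$
The quotient $\CH_{J,\tau}/\CH'$ is filtered by the reductions $V_{\rho,j}$ of the modules $(\varphi^{-j})^*E'_\rho$, for $0\leq j<J$, $\rho\in\sigma^jI\tau$ and $(\rho,j)\neq(\tau,0)$. Each $V_{\rho,j}$ is locally free over $R/\varpi_{\rho,j}$.

On the reduced special fibre we have $\theta_{\rho,j}=\mathrm{Fr}^j\circ\theta_{\tau,0}$. Hence on that fibre
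\begin{equation}\label{fr}
(\mathrm{Fr}^j)^*V_{\rho,j}\simeq E'_\rho,\qquad(\mathrm{Fr}^j)^*\CH_{j,\tau}\simeq\CH_{0,\rho}\qquad(\rho\in\sigma^jI\tau).
\end{equation}

{\bf Step 3. Descent.} Let $J\geq1$ be minimal with $p^J>x$. Define $E_\tau^x$ as the image of $\CH_{J,\tau}$ in $E_\tau[1/p]$, and $(Q^x_\tau)^\vee$ as the image of $\CH_{J,\tau}^\vee$ in $Q_\tau^\vee[1/p]$. If $p>x\geq|d_K|$, then $\CH_{J,\tau}=\CH'$ and nothing changes. Statement (a) follows from \eqref{val}.

These lattices are finitely generated and are determined modulo a power of $p$. So they glue on $\CY^+$ and come from a finite cover of $\CY$. After a blow-up and a further alteration they are locally free. Since the construction commutes with base change, we may assume this from the start. The sequence $0\to Q^x_\tau\to\CH_{J,\tau}\to E^x_\tau\to0$ is then exact.

In the Grothendieck group of perfect complexes supported above $\fp$, the difference between $H^x_\tau$ and $H_\tau$ is consequently
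\begin{equation}\label{K}
[H^x_\tau:H_\tau]=\sum_{\rho,j}[V_{\rho,j}]-[E_\tau/\tau(\fd)E_\tau].
\end{equation}
This group is unaffected by $p$-adic completion and commutes with the limit over finite covers \cite[2.6, 3.20]{TT}. Thus \eqref{fr} and \eqref{K} hold on some alteration of $\CY$. We treat the finitely many $p\leq x$ together.

{\bf Step 4. Conclusion.} Choose $M$ such that $F\otimes M$ and $F^\vee\otimes M$ are globally generated for all $F\in\CF$. Then $\CH_{0,\rho}\otimes M$ and $\CH_{0,\rho}^\vee\otimes M$ are nef on the special fibre, being extensions of nef bundles. By \eqref{fr}, their quotients $(\mathrm{Fr}^J)^*F^x\otimes M$ are nef. Since $p^J>x$, this proves (b), for all primes $p$.

A bundle on a principal divisor has derived restriction of class zero to the support of that divisor. Hence $[\CH_{1,\tau}]=[\CH']=[H_\tau]$ on the reduced special fibre. By \eqref{fr} we get $\ch_l(H_{\sigma\tau})=p^l\ch_l(H_\tau)$ there. Since $\sigma$ has finite order, (c) follows.

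By (c), changing the lattices in $y$ does not affect $h(\ch_l(H_\tau)y)$. The integrals which compare the Hodge metrics with the reference metrics do not depend on the lattices. So the difference in (d) is the degree of $y$ on the localised Chern character of \eqref{K}.

The divisor of $\varpi_{\rho,j}$ has trivial normal bundle. Therefore the localised $\ch_l$ of $V_{\rho,j}$ is $\ch_{l-1}(V_{\rho,j})\cap[\operatorname{div}\varpi_{\rho,j}]$. By \eqref{fr} and the constancy of degrees under specialisation, it contributes
$$\operatorname{val}(\varpi_{\rho,j})\,p^{-j(l-1)}e(\rho)\log p$$
to the average over $\fp$. The last term of \eqref{K} contributes $-\operatorname{val}(\tau(\fd))e(\tau)\log p$. Inserting \eqref{val} gives (d).
\end{proof}

\section{The Hodge index theorem for classes which are not big}\label{sindex}

A hermitian line bundle is \emph{nef} if it is nef on the closed fibres, its curvature is semipositive and all algebraic points have non-negative height. We use two theorems, on a normal projective arithmetic variety whose generic fibre has dimension $m$.
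\begin{itemize}
\item Intersection numbers of nef line bundles are non-negative \cite{Zh}.
\item If $N_1,\dots,N_{m-1}$ are nef with big generic fibres and $\deg(\Delta N_1\cdots N_{m-1})=0$, then $\Delta^2N_1\cdots N_{m-1}\leq0$ \cite[Th.~1.3]{YZ1}.
\end{itemize}
Fix $W$ as in section \ref{sdef} and a sufficiently ample hermitian line bundle $T$ on a model of $W$. We write $[B]$ for the trivial line bundle with constant height $B$.

\begin{lemma}\label{reg}
For each tautological bundle $\xi$ and each large $x$ there is a smooth weight $\psi_x=O(\log x)$ whose curvature is at least $-x^{-1}c_1(T)$. These weights can be chosen so that replacing the Hodge weights by the $\psi_x$ changes any given intersection number by $o(1)$, independently of the models.
\end{lemma}

\begin{proof}
We follow Demailly's method. Fix a large integer $c$ and let $k=\lceil cx\rceil$. Given $w\in W(\C)$, cut off a local frame of $k\xi+cT$ near $w$ at a fixed scale. Correct it to a holomorphic section by the $L^2$-estimate \cite[Ch.~VIII]{De}, using the weight $k\psi$ and a logarithmic pole at $w$. The summand $cT$ absorbs the canonical bundle and the curvature of the pole.

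By \eqref{growth}, $\int e^{-k\psi}\leq C^k\int\varrho^{Ck}\leq k^{C'k}$ for a smooth volume form. As $\psi\leq C$, the mean value inequality shows that the resulting section has norm $1$ at $w$ and norm at most $k^{C''k}$ everywhere, for the reference metrics.

Take $k^{-1}\log\max\|s\|^2$ over finitely many such sections and subtract a constant. We get a weight $\psi'$ with the required curvature bound and with $-C\log x\leq\psi'\leq-\log x$.

The weight $\max(\psi,\psi')$ lies between two truncations $\psi^j$ whose levels tend to infinity with $x$. After adding fixed multiples of $T$, intersection numbers are monotone in the weights. This gives the convergence. Finally, approximate $\max(\psi,\psi')$ from above by a smooth weight with the same curvature bound \cite{BK}.
\end{proof}

Let $\xi_x$ be $\xi$ with the weight $\psi_x$ and the lattice coming from $F^x$. Propositions \ref{height} and \ref{frob}(a),(b) and Lemma \ref{reg} show that, on a common model,
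\begin{equation}\label{nef}
\xi_x+x^{-1}T+[C\log x]\quad\text{is nef.}
\end{equation}

\begin{lemma}\label{null}
Let $\xi$ be a non-negative rational combination of tautological bundles whose Hodge curvature satisfies $c_1(\xi)^{k+1}=0$. Let $z$ be a polynomial of complementary degree in tautological bundles and fixed smooth hermitian line bundles. Then, as $x\to\infty$:
\begin{itemize}
\item[\rm(i)] $\xi_x^{k+2}z_x\to0$;
\item[\rm(ii)] $\xi_x^{k+1}z_x\to0$ if $\deg(\xi^kz)=0$.
\end{itemize}
\end{lemma}

\begin{proof}
We shall only use that $\xi$ is nef on $W$ and that $\deg(\xi^{k+1}T^{m-k-1})=0$, which follows from (R1). If $\deg(\xi^kT^{m-k})=0$, both assertions follow from (i) for $k-1$. So we may assume that this degree is positive. We may also assume $k<m$, as otherwise there is nothing to prove.

Put $\epsilon=1/x$ and $B=C\log x$. By \eqref{nef}, $N=\xi_x+C\epsilon T+[B]$ is nef if $C$ is large. Call $P$ \emph{admissible} if it is nef and of the form $\eta_x+cT+[B]$, where $\eta$ is tautological or fixed and $\eta+cT$ is a fixed ample class on $W$. Every factor of $z_x$ is a difference of two admissible classes.

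Products of admissible classes are $O(B)$. To see this, replace the factors one at a time by fixed nef models. At each step the change of metric is $O(B)$, the change of lattice is bounded by Proposition \ref{frob}(a), and the other factors are nef. By multilinearity the same bound holds for products involving $N$.

Fix admissible $P_2,\dots,P_{m-k}$ and put
$$q(a,b)=a\,b\,N^kP_2\cdots P_{m-k},\qquad q_0(a)=\deg(a\,N^kP_2\cdots P_{m-k}).$$
The form $q$ is negative semidefinite on the kernel of $q_0$. For admissible $P$, the number $q_0(P)$ has a positive limit, whereas $q_0(N)=O(\epsilon)$. So $N'=N-tP$ lies in the kernel for some $t=O(\epsilon)$. From $q(N',N')\leq0$ we obtain
$$0\leq q(N,N)\leq2t\,q(N,P)-t^2q(P,P)=O(\epsilon B).$$
Expanding $\xi_x=N-C\epsilon T-[B]$ gives (i), because $B\,q_0(N)=O(\epsilon B)$.

We also have $q(N',N')=O(\epsilon B)$. Let $P'$ be admissible, and apply the Cauchy--Schwarz inequality to $N'$ and $P/q_0(P)-P'/q_0(P')$. We find
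$$\frac{q(N,P)}{q_0(P)}-\frac{q(N,P')}{q_0(P')}=O(\sqrt\epsilon\,B).$$
Changing one factor at a time, we get a number $c_x=O(B)$ such that
$$N^{k+1}P_1\cdots P_{m-k}=c_x\deg(\xi^kP_1\cdots P_{m-k})+O(\sqrt\epsilon\,B)$$
for all admissible $P_i$. If $\deg(\xi^kz)=0$, linearity gives $N^{k+1}z_x\to0$. Expanding $N$ once more gives (ii).
\end{proof}

\begin{prop}\label{van}
Let $V$ be a set of places and $\nu=\sum_{v\in V}n_v$. Let $f\in\bigotimes_{v\in V}\CP_v$ be homogeneous, and let $y$ be a test class such that $fy$ has degree $\dim Y+1$. Then $h_x(fy)\to0$ in each of the following cases:
\begin{itemize}
\item[\rm(i)] $f$ has degree at least $\nu+2$;
\item[\rm(ii)] $V=\{v\}$, $f$ has degree $n_v+1$, and $\deg(\lambda_v^{n_v}y)=0$.
\end{itemize}
\end{prop}

\begin{proof}
In both cases $\deg(f^\flat y+fy^\flat)=0$, by (R1) and the properties of the Chern forms. So only the first term of \eqref{defh} matters.

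We may assume that $f$ is a product of Segre classes. Let $r$ be the relative dimension of the corresponding product of projective bundles. By polarisation, $f$ is a linear combination of direct images of powers $\xi^{r+i}$, where $i$ is the degree of $f$ and $\xi$ is a non-negative combination of the tautological bundles of this product.

The curvature of $\xi$ is locally pulled back from a manifold of dimension $k=\nu+r$. In case (ii), the fibre integral of $c_1(\xi)^k$ is moreover a constant multiple of $\lambda_v^{n_v}$. Now apply Lemma \ref{null}, on a $W$ which also contains the factors needed for $y$.
\end{proof}

\section{Logarithmic derivatives of Artin $L$-functions and Chern numbers of Gauss-Manin bundles}\label{sproof}

Fix $l\geq2$ and put
$$u_\tau=\ch_l(H_\tau)+(-1)^l\ch_l(H_{\bar\tau}),\qquad e_\tau=\ch_{l-1}(E_\tau)+(-1)^l\ch_{l-1}(E_{\bar\tau}).$$
The group $\Gamma$ acts on the functions on $\Sigma$ of parity $l$ by $(s\phi)(\tau)=\phi(s^{-1}\tau)$. Let $\mathbf Z_l$ be the operator which is multiplication by $Z_l(\chi)$ on the $\chi$-isotypic part. For a family $\CY$ and a test class $y$ of degree $\dim Y+1-l$, define the \emph{defect}
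$$\delta_\tau(y)=h(u_\tau y)+\big(\mathbf Z_l\deg(e_\bullet y)\big)(\tau).$$
Theorem \ref{main} says that $\delta_\tau(y)=0$ for $y\in\CP$ when $\CY$ is an alteration of $\bar\CS$.

\begin{lemma}\label{defect}
\begin{itemize}
\item[\rm(a)] We have $\lim_xh_x(u_\tau y)=\delta_\tau(y)+\kappa_l\deg(e_\tau y)$, for a constant $\kappa_l$ depending only on $l$.
\item[\rm(b)] $\delta_\tau(y)$ does not depend on the models of the bundles in $y$, nor on whether they carry Hodge or smooth metrics.
\item[\rm(c)] If $Z\subset Y$ is a smooth divisor and $Z+D$ has strict normal crossings, then $\delta_\tau([Z]\,y)$ is the defect of $y$ on $Z$.
\item[\rm(d)] Let $K'\supset K$ be totally real or CM, according as $K$ is, and let $\tau'$ extend $\tau$. The defect $\delta_{\tau'}$ of $G\otimes_{\CO_K}\CO_{K'}$ is the defect $\delta_\tau$ of $G$.
\end{itemize}
\end{lemma}

\begin{proof}
The series in Proposition \ref{frob}(d) converges absolutely as $x\to\infty$, because $l\geq2$. On the $\chi$-isotypic part its limit is multiplication by
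$$\frac1{\chi(1)}\Big(-\frac{L'(\bar\chi,l)}{L(\bar\chi,l)}-\log\mathfrak f_\chi\Big),$$
where $\mathfrak f_\chi$ is the Artin conductor. The gamma factor of $L(\chi,s)$ is the $\chi(1)$-th power of a function which depends only on the parity of $l$. By the functional equation, the displayed number is therefore $Z_l(\chi)+\kappa_l$, with $\kappa_l$ independent of $\chi$. This is (a).

The form $u_\tau$ vanishes. So (b) follows from (R2) and Proposition \ref{frob}(c), and (c) follows from (R3).

In (d), the definitions give $H_{\tau'}=H_\tau\otimes\tau'(\fd_{K'/K})^{-1}$, with the metric multiplied by constants. Such a twist changes $h(\ch_l(H_\tau)y)$ by a multiple of $\deg(\ch_{l-1}(H_\tau)y)=0$. Finally, $\mathbf Z_l$ is compatible with inflation of characters.
\end{proof}

The next lemma is the only place where we use the theorem of Maillot and R\"ossler. Let $(k,q)$ be $(\Q(\sqrt{-1}),2)$ or $(\Q(\sqrt{-3}),3)$. If $l$ is even put $\eta=1$. If $l$ is odd, assume that $k\subset K$ and let $\eta(\tau)=\pm1$ according to the restriction of $\tau$ to $k$.

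\begin{lemma}\label{sum}
If $G$ is an abelian scheme over the whole of $\CY$, then $\sum_\tau\eta(\tau)\delta_\tau(y)\in\bar\Q\log q$.
\end{lemma}

\begin{proof}
Let $k_0=k$ if $l$ is odd and $k_0=\Q$ if $l$ is even. Apply \cite[Th.~7.26]{MR} to the field $k$. For odd $l$ use $G$ and the quadratic character, and for even $l$ use $G\otimes\CO_k$ and the trivial character. The theorem states that
$$\sum_{\tau_0}\eta(\tau_0)\widehat\ch_l(H_{\tau_0})=-2Z_l(\eta)\sum_{\tau_0}\eta(\tau_0)\ch_{l-1}(E_{\tau_0})$$
in the arithmetic Chow group of $\CY[1/q]$ with coefficients in $\bar\Q$, where $\tau_0$ runs over the embeddings of $k_0$. This gives the lemma with $k_0$ in place of $K$.

The module $H^1_{\rm dR}$ is locally free over $\CO_K\otimes\CO_\CY$. So the map from its $\tau_0$-quotient to the sum of its $\tau$-quotients, for $\tau|\tau_0$, has a cokernel filtered by reductions of these $\tau$-quotients modulo ideals of $\CO_L$. Each piece contributes a multiple of $\deg(\ch_{l-1}(H_\tau)y)=0$. Thus $h(\ch_l(H_{\tau_0})y)=\sum_{\tau|\tau_0}h(\ch_l(H_\tau)y)$, and the lemma follows.
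\end{proof}

Now let $\tau\in v$ and let $y_v\in\CP_v$ have degree $n_v+1-l$. By Proposition \ref{van}(ii) and Lemma \ref{defect}(a), $\delta_\tau(y_vz)$ vanishes whenever $\deg(\lambda_v^{n_v}z)$ does. Call a family \emph{$v$-dominant} if its period map to $\CD_v$ has generic rank $n_v$. For such a family there is thus a unique number $c_\tau(y_v)$ with
\begin{equation}\label{c}
\delta_\tau(y_vz)=c_\tau(y_v)\deg(\lambda_v^{n_v}z)\quad\text{for all test classes }z .
\end{equation}

\begin{lemma}\label{const}
The number $c_\tau(y_v)$ is the same for all $v$-dominant families which are generically finite over their image in $\bar\CS$.
\end{lemma}

\begin{proof}
It is unchanged by alterations, so it depends only on the image $Z_0\subset S$. Join $Z_0$ to $S$ by a chain of irreducible subvarieties $Z_i$, each of codimension one in the next. All of them are $v$-dominant.

Choose a family $Y$ generically finite over $Z_{i+1}$ and a smooth divisor $Z\subset Y$ which dominates $Z_i$, such that $Z+D$ has strict normal crossings. In \eqref{c} take for $z$ the product of $[Z]$ with a power of an ample class, and use Lemma \ref{defect}(c).
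\end{proof}

\begin{lemma}\label{mono}
Let $\CY$ be an alteration of $\bar\CS$, let $\tau\in v$, and let $y=\prod_wy_w$ with $y_w\in\CP_w$ homogeneous. Then $\delta_\tau(y)=0$ unless $y_w$ has degree $n_w$ for every $w\neq v$.
\end{lemma}

\begin{proof}
Suppose that $y_w$ has degree $i\neq n_w$ for some $w\neq v$. Since $\dim Y=\sum n_u$, the form $e_\tau y$ vanishes. By Lemma \ref{defect}(a) it suffices to show that $h_x(u_\tau y)\to0$.
\begin{itemize}
\item If $i<n_w$, apply Proposition \ref{van}(i) to $f=u_\tau\prod_{u\neq w}y_u$ and the set of places other than $w$.
\item If $i\geq n_w+2$, apply it to $f=y_w$.
\item If $i=n_w+1$, apply Proposition \ref{van}(ii) to $f=y_w$. Its hypothesis holds because the form $u_\tau$ vanishes.\qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{mono} and \eqref{c}, we must show that $c_\tau(y_v)=0$. If $l$ is odd we may assume that $K$ is a CM field, since otherwise $u_\tau=e_\tau=0$.

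Let $K'\supset K$ be as in Lemma \ref{defect}(d). Extending the scalars of the PEL datum to $K'$ gives a Shimura variety $S'$ and, after a change of level, a finite map $S\to S'$. For a place $v'$ above $v$ we have $\CD_{v'}=\CD_v$, so $S$ is $v'$-dominant. By Lemmas \ref{defect}(d) and \ref{const}, we may replace $S$ by $S'$.

A proper rational boundary component of $S'$ is proper in every factor of its domain. Hence the codimension of the boundary in the minimal compactification is at least the number of places of $K'$. Choosing $K'$ large, we may therefore assume that:
\begin{itemize}
\item the boundary of $S$ is empty or has codimension at least $n_v+l+1$;
\item $n\geq n_v+l$;
\item if $l$ is odd, $K$ contains $\sqrt{-1}$ and $\sqrt{-3}$.
\end{itemize}

Let $y\in\CP_v$ have degree $i\leq n_v$ and put $m=n+1-l-i$. The boundary of the integral minimal compactification has no vertical component, so its dimension is less than $m$. Choose successively $m$ sections of powers of $\lambda$ with no common zero on it. At each step it suffices to avoid finitely many closed points, which leaves a Zariski dense set of choices. By Bertini's theorem we may thus assume that their divisors on $Y$ meet each other and $D$ transversally.

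Over the closure of their intersection, $G$ is an abelian scheme. Lemmas \ref{defect}(b),(c) and \ref{sum} give
\begin{equation}\label{rel}
\sum_\rho\eta(\rho)\,\delta_\rho(y\lambda^m)\in\bar\Q\log q .
\end{equation}

Expand $\lambda=\sum_w\lambda_w$ and use Lemma \ref{mono} and \eqref{c}. Write $y\lambda_v^{n_v-i}=r(y)\lambda_v^{n_v}$ as forms, with $r(y)\in\Q$. The terms of \eqref{rel} with $\rho\notin v$ add up to $\frac{m!}{(n_v-i)!}\,r(y)\,b$, where
$$b=\deg\Big(\prod_u\lambda_u^{n_u}\Big)\sum_{\substack{w\neq v\\ n_w\geq l-1}}\ \sum_{\rho\in w}\frac{\eta(\rho)\,c_\rho(\lambda_w^{n_w+1-l})}{(n_w+1-l)!\,\prod_{u\neq v,w}n_u!}$$
does not depend on $y$.

Take first $y=\lambda_v^{n_v}$. As $l\geq2$, the terms with $\rho\in v$ vanish by Lemma \ref{mono}. So $b\in\bar\Q\log q$.

Take next $y=y_v$. The terms with $\rho\in v$ now add up to a non-zero rational multiple of $c_\tau(y_v)$. So $c_\tau(y_v)\in\bar\Q\log q$.

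This holds for $q=2$ and for $q=3$. Since $\log3/\log2$ is transcendental by the Gelfond--Schneider theorem, we conclude that $c_\tau(y_v)=0$.
\end{proof}

\begin{comp}\label{comp}
On every family which is generically finite over its image, $\delta_\tau(y_vz)=0$ for all test classes $z$ and all $y_v\in\CP_v$ of degree at least $n_v+1-l$. In particular, if $l>n_v$ for all $v$, the formula of Theorem \ref{main} holds on every subvariety of $S$.
\end{comp}

Indeed, if the degree exceeds $n_v+1-l$ this is Proposition \ref{van}(i). In the remaining degree it follows from Lemma \ref{const} if the family is $v$-dominant, and from Proposition \ref{van}(ii) otherwise.

\section{Examples}\label{sex}

{\bf Hilbert modular varieties. Proof of Corollary \ref{hilb}.} Order the embeddings $\tau_1,\dots,\tau_d$. Let $L_1,\dots,L_d$ be the graded line bundles of the corresponding filtration of $E$, so that $\lambda=\sum L_i$. Scale the Hodge metric so that the principal polarisation gives an isometry $Q\simeq E^\vee$. This induces the stated metric on $\lambda$, and it does not affect Theorem \ref{main}.

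Let $\omega_i$ be the class of $L_i$ on the generic fibre, so that $\omega_i^2=0$ as a form. Let $(z_{ik})$ be the matrix of $\mathbf Z_2$ on the permutation representation on $\Sigma$. Theorem \ref{main} says that
$$h(\ch_2(H_{\tau_i})y)=-\sum_kz_{ik}\deg(\omega_ky).$$
Decomposing the permutation representation, we find
$$\sum_iz_{ii}=\frac{\zeta_K'(-1)}{\zeta_K(-1)}+\frac d2,\qquad\sum_{i,k}z_{ik}=d\Big(\frac{\zeta_\Q'(-1)}{\zeta_\Q(-1)}+\frac12\Big).$$

It remains to compare $L_i$ with $E_{\tau_i}$. For $i\neq k$ let $\mathfrak a_{ik}\subset\CO_L$ be the ideal generated by the values of $\tau_i-\tau_k$ on $\CO_K$, and put $v_{ik}=\log N\mathfrak a_{ik}/[L:\Q]$. Then $\sum_{k\neq i}v_{ik}=\frac1d\log d_K$.

Apply the argument leading to \eqref{four} to the $i$-th step of the filtration instead of the first. It gives a model $Q'_i$ of $Q_{\tau_i}$ with
$$[L_i\oplus Q_i':H_{\tau_i}]=\sum_{k<i}[L_k/\mathfrak a_{ik}L_k]-[\tau_i(\fd)^{-1}L_i/L_i].$$
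Since $Q_{\tau_i}=E[\tau_i]^\vee$, we have $\det H_{\tau_i}=\tau_i(\fd)^{-1}$. Taking first Chern classes shows that $L_i+Q'_i$ comes from $\CO_L$ and has height $\gamma_i=\sum_{k<i}v_{ik}$. Hence $\ch_2(L_i\oplus Q'_i)=L_i^2-[\gamma_i]L_i$ in all intersection numbers. We obtain $h(L_i^2y)=\sum_kc_{ik}\deg(\omega_ky)$, where
$$c_{ii}=-z_{ii}+\gamma_i-\tfrac1d\log d_K,\qquad c_{ik}=-z_{ik}+v_{ik}\ \ (k<i),\qquad c_{ik}=-z_{ik}\ \ (k>i).$$
As $\sum\gamma_i=\frac12\log d_K$, this gives $\sum c_{ii}=-\sum z_{ii}-\frac12\log d_K$ and $\sum_{i,k}c_{ik}=-\sum_{i,k}z_{ik}$.

In $(\sum L_i)^{d+1}$ only the monomials $L_i^2\prod_{j\neq i}L_j$ and $L_i^3\prod_{j\neq i,k}L_j$ contribute. Their values are $c_{ii}$ and $c_{ik}$ times $\deg(\omega_1\cdots\omega_d)$. Therefore
$$\frac{h(\lambda^{d+1})}{\deg(\lambda^d)}=(d+1)\Big(\frac12\sum_ic_{ii}+\frac16\sum_{i\neq k}c_{ik}\Big)=\frac{d+1}6\Big(2\sum_ic_{ii}+\sum_{i,k}c_{ik}\Big),$$
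which is the formula of the corollary.\qed

{\bf A non-abelian cubic field.} Let $K$ be a totally real cubic field with $\Gamma=\mathfrak S_3$, and let $\chi$ be the irreducible character of dimension $2$. The off-diagonal entries of $\mathbf Z_2$ equal $\frac13(Z_2(1)-Z_2(\chi))$. On the Hilbert modular threefold we thus have
$$\frac{h\big(\ch_2(H_{\tau_1})\,\omega_1\omega_3\big)}{\deg(\omega_1\omega_2\omega_3)}=\frac16\,\frac{L'(\chi,-1)}{L(\chi,-1)}-\frac13\,\frac{\zeta_\Q'(-1)}{\zeta_\Q(-1)} .$$

\end{document}
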